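# A Constant Fraction of the Maximin Share for Subadditive Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every instance with indivisible goods and monotone subadditive valuations has an allocation giving each agent at least $1/11$ of her maximin share (MMS), and indeed of her anyprice share. The best previous guarantee for $n$ agents was $\Omega(1/\log^* n)$, and the existence of a constant guarantee was open. We also show that every agent can receive half of her MMS if each good may be used four times. Without copying goods, every agent can receive half of her 1-out-of-$34n$ maximin share, and here the factor one half is optimal. The main new tool is a selection lemma for monotone constraints that needs no bound on the dependencies between them.

## 1. Introduction

There are $n$ agents and a set $M$ of $m$ indivisible goods. Agent $i$ has a valuation $v_i:2^M\to\mathbb R_{\ge0}$. Throughout, valuations are monotone, satisfy $v_i(\emptyset)=0$, and are subadditive: $v_i(S\cup T)\le v_i(S)+v_i(T)$. A *$d$-multi-allocation* is a tuple $(A_1,\dots,A_n)$ of subsets of $M$ in which every good lies in at most $d$ sets. An *allocation* is a $1$-multi-allocation. Leftover goods can be handed out arbitrarily.

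For a positive integer $N$, let
$$\mathrm{MMS}_i(N)=\max_{(S_1,\dots,S_N)}\ \min_j v_i(S_j),$$
where the maximum is over partitions of $M$ into $N$ parts. The *maximin share* of agent $i$ is $\mathrm{MMS}_i(n)$ [Bud11].

Call a random set $S\subseteq M$ *$N$-thin* if $\Pr[e\in S]\le 1/N$ for every good $e$. Let $\mathrm{APS}_i(N)$ be the largest $\theta$ for which some $N$-thin random set always satisfies $v_i(S)\ge\theta$. This is the *anyprice share* at entitlement $1/N$ [BEF24]. It is nonincreasing in $N$. A uniformly random part of an $N$-partition is $N$-thin, so
$$\mathrm{APS}_i(N)\ge \mathrm{MMS}_i(N).$$

### Previous results

The following fractions of the maximin share were known to be achievable for all subadditive instances.

| Guarantee | Source |
|---|---|
| $\Omega(1/\log m)$ | Ghodsi, Hajiaghayi, Seddighin, Seddighin and Yami [GHS+18] |
| $\Omega(1/(\log n\log\log n))$ | Seddighin and Seddighin [SS24] |
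| $1/(14\log n)$ | Feige and Huang [FH25] |
| $\Omega(1/(\log\log n)^2)$ | Seddighin and Seddighin [SS25] |
| $1/(8\log\log n)$ | Feige [Fei25] |
| $\Omega(1/\log^* n)$ | Li and Sun [LS26] |

The last three results pass through multi-allocations that give every agent half of her MMS. The multiplicity is $O(\log\log n)$ in [SS25] and $1+\log^*n$ in [LS26]. No guarantee above $1/2$ is possible [GHS+18], and $1/2$ is attained for $n\le4$ [CCMS25]. The existence of a constant guarantee is stated as open in [Fei25, MNP+26, LS26].

### New results

**Theorem 1.** Every instance has an allocation in which, for every agent $i$,
$$v_i(A_i)\ \ge\ \tfrac1{11}\,\mathrm{APS}_i(n)\ \ge\ \tfrac1{11}\,\mathrm{MMS}_i(n).$$

On the way we prove two further results.

**Theorem 2.** Every instance has an allocation with $v_i(A_i)\ge\frac12\mathrm{APS}_i(34n)\ge\frac12\mathrm{MMS}_i(34n)$ for every $i$. For $n\ge 2$ the factor $\frac12$ cannot be increased, even for the MMS and even if $34n$ is replaced by any larger integer.

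**Theorem 3.** Every instance has a $4$-multi-allocation with $v_i(A_i)\ge\frac12\mathrm{APS}_i(n)$ for every $i$.

These are existence theorems. We do not claim polynomial-time algorithms.

The proofs use the minimax theorem, Nash's theorem for finite games, and one further result.

**Theorem F** (Feige [Fei25, Theorem 1]). Let $d\ge2$ be a power of two, and let $(B_i)$ be a $d$-multi-allocation for agents with subadditive valuations $v_i$. Suppose $v_i(\{e\})\le\delta_i$ for all $i$ and all $e\in B_i$. Then there is an allocation $(A_i)$ with
$$v_i(A_i)\ge \frac{v_i(B_i)}d-\frac{d-1}d\,\delta_i\qquad\text{for every } i.$$

### Method and credit

Agents place bids on goods. A subadditive agent has a cheap random bid that wins half of her share with probability $1/2$ against any fixed competition of bounded total size. This rests on the known idea of imitating the opponent's bid distribution [FFGL13, CC23]. The minimax form that we use (Lemma 5) is a variant of arguments in [NPS24, LS26].

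Independent random bids satisfy most agents, and the difficulty is to satisfy all of them. Our new step, Lemma 4, does this. Unsatisfied agents redraw their bids from a table of samples, as in Moser and Tardos [MT10]. There is no sparse dependency graph here, since every agent's success may depend on every bid. Instead we combine monotonicity with ghost-sample symmetrization, a technique from [VC71, HW87].

Sections 4 and 5 then follow the layering and rounding framework of [SS24, SS25, Fei25].

**Notation.** Vectors lie in $\mathbb R_{\ge0}^M$. Inequalities and maxima of vectors are coordinatewise, and $|x|=\sum_e x_e$. We write $[k]=\{1,\dots,k\}$.

## 2. The selection lemma

Call a relation $\succ$ on $\mathbb R_{\ge0}^M$ *monotone* if $x\succ p$ and $p'\le p$ imply $x\succ p'$. We read $x\succ p$ as "$x$ beats $p$".

**Lemma 4.** Let $q\ge1$. For each $i\in[q]$, let $\succ_i$ be a monotone relation and let $\mu_i$ be a finitely supported distribution on $\mathbb R_{\ge0}^M$. Suppose that, for $X\sim\mu_i$:

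* **(a)** $\mathbb E|X|\le1$;
* **(b)** $\Pr[X\succ_i p]\ge\frac12$ for every fixed $p$ with $|p|\le 34q-3$.

Then there are vectors $x_i\in\operatorname{supp}\mu_i$ such that $x_i\succ_i\sum_{j\ne i}x_j$ for every $i\in[q]$.

*Proof.* Suppose that no such vectors exist.

For each *cell* $u=(i,s,\ell)\in[q]\times[q+1]\times[6]$, draw $X_u\sim\mu_i$ independently. For such a cell, write $\succ_u$ for $\succ_i$. The six cells $(i,s,\cdot)$ form the $s$-th *block* of agent $i$.

**Step 1: a resampling process.** Open the first block of every agent. At any time, an agent's *current* block is her most recently opened one. Call agent $i$ *stuck* if no vector in her current block beats, under $\succ_i$, the sum of all vectors in the other agents' current blocks.

There is always a stuck agent. Otherwise, choose for each $i$ a vector $x_i$ in her current block that beats this sum. The sum is at least $\sum_{j\ne i}x_j$. By monotonicity, $x_1,\dots,x_q$ would satisfy the conclusion of the lemma.

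Repeat the following $q$ times: take the stuck agent of least index, *discard* her current block, and open her next block. In total, $2q$ blocks are opened and $q$ of them are discarded.

Let $C$ be the sum of $|X_u|$ over all opened cells, including the discarded ones. The choice of the next block to open depends only on the blocks already opened. So, conditional on the past, the entries of that block have their original distribution. By (a), $\mathbb EC\le 6\cdot2q=12q$. If $\Pr[C>16q]\ge3/4$, we would have $\mathbb EC>12q$. Hence
$$\Pr[C\le16q]>\tfrac14. \tag{1}$$

**Step 2: witness events.** Let $\mathcal T$ be the set of $t\in\mathbb Z_{\ge0}^q$ with $\sum_it_i=q$. Then
$$|\mathcal T|=\binom{2q-1}{q}\le4^{q-1}, \tag{2}$$
because $\binom{2q-1}{q}=\binom{2q-1}{q-1}$ and these two numbers sum to at most $2^{2q-1}$. For $t\in\mathcal T$, define the sets of cells
$$D_t=\{(i,s,\ell):s\le t_i\},\qquad I_t=\{(i,s,\ell):s\le t_i+1\}.$$
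Thus $D_t\subseteq I_t$ and $|D_t|=6q$. Let $E_t$ be the event that
$$\sum_{u\in I_t}|X_u|\le16q\qquad\text{and}\qquad X_u\not\succ_u\sum_{w\in I_t\setminus\{u\}}X_w\quad\text{for all }u\in D_t .$$
This event concerns a fixed set of cells. Its definition does not refer to the process.

Suppose the process discards exactly $t_i$ blocks of each agent $i$. Then $I_t$ is the set of opened cells and $D_t$ is the set of discarded cells. When a cell $u$ was discarded, $X_u$ failed to beat a sum over some subset of $I_t\setminus\{u\}$. By monotonicity, it also fails to beat the sum over all of $I_t\setminus\{u\}$. So if $C\le16q$, then $E_t$ holds. By (1),
$$\sum_{t\in\mathcal T}\Pr[E_t]>\tfrac14. \tag{3}$$

We now show that $\Pr[E_t]\le4^{-q}$ for every $t$. Together with (2), this contradicts (3).

**Step 3: symmetrization.** Fix $t$, and write $D=D_t$ and $I=I_t$. For each $u\in D$, draw a *ghost* $Y_u$ with the same distribution as $X_u$, independently of everything else. For $u\in D$, put
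$$P_u=\sum_{w\in I\setminus\{u\}}X_w+\sum_{w\in D\setminus\{u\}}Y_w,\qquad \xi_u=\mathbf 1[X_u\succ_uP_u],\qquad \eta_u=\mathbf 1[Y_u\succ_uP_u].$$

For $w\in D$, exchanging $X_w$ and $Y_w$ preserves the joint distribution of all the vectors. It also leaves every $P_u$ unchanged: if $u\neq w$ then both vectors occur in $P_u$, and if $u=w$ then neither does. So the exchange swaps $\xi_w$ with $\eta_w$ and fixes all other indicators. Averaging over all $2^{|D|}$ sets of exchanges gives
$$
\begin{aligned}
\mathbb E\prod_{u\in D}(1-\xi_u)(1+\eta_u)
&=\mathbb E\prod_{u\in D}\frac{(1-\xi_u)(1+\eta_u)+(1-\eta_u)(1+\xi_u)}2\\
&=\mathbb E\prod_{u\in D}(1-\xi_u\eta_u)\ \le\ 1 .
\end{aligned}
$$
Let $G=\sum_{u\in D}\eta_u$. The product on the left is always nonnegative. On $E_t$, monotonicity gives $\xi_u=0$ for all $u\in D$, so the product equals $2^G$. Therefore
$$\mathbb E\big[\mathbf 1_{E_t}\,2^G\big]\le1. \tag{4}$$

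**Step 4: many ghosts succeed.** Condition on any value of the table $\mathbf X=(X_u)$ for which $E_t$ holds. The ghosts remain independent, with their original distributions. Fix $u\in D$. By (a) and Markov's inequality, with probability at least $2/3$,
$$\sum_{w\in D\setminus\{u\}}|Y_w|\le3(6q-1).$$
In that case $|P_u|\le16q+18q-3=34q-3$. Since $Y_u$ is independent of $P_u$, (b) gives $\mathbb E[\eta_u\mid\mathbf X]\ge\frac23\cdot\frac12=\frac13$.

Hence $\mathbb E[G\mid\mathbf X]\ge2q$ on $E_t$. By Jensen's inequality, $\mathbb E[2^G\mid\mathbf X]\ge4^q$ on $E_t$. Now (4) gives $\Pr[E_t]\le4^{-q}$, as required. ∎

## 3. Proof of Theorem 2

In this section and the next, each agent $i$ has a fixed target $\theta_i\ge0$. A set $T$ is *acceptable* for $i$ if $v_i(T)\ge\theta_i/2$. Agent $i$ *has supply $N$* if there is an $N$-thin random set $S$ that always satisfies $v_i(S)\ge\theta_i$. An agent with supply $N$ also has every smaller positive supply. By subadditivity:

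> $(\ast)$ If $v_i(S)\ge\theta_i$ and $S=T\cup T'$, then $T$ or $T'$ is acceptable for $i$.

Define
$$x\succ_ip\iff\{e\in M:x_e>p_e\}\text{ is acceptable for }i.$$
This relation is monotone because $v_i$ is monotone.

**Lemma 5.** Suppose agent $i$ has supply $N$, and let $0\le b<N$. Then there is a finitely supported random vector $X$ such that $\mathbb E|X|\le1$ and $\Pr[X\succ_ip]\ge\frac12$ for every $p$ with $|p|\le b$.

*Proof.* Let $S$ witness the supply. Choose $\varepsilon>0$ with $b+\varepsilon m\le N$. Let $\mathcal P$ be the finite set of vectors $p\in(\varepsilon\mathbb Z_{\ge0})^M$ with $|p|\le b$. For $a,p\in\mathcal P$, let
$$\pi(a,p)=\Pr_S\big[\{e\in S:a_e\ge p_e\}\text{ is acceptable for }i\big].$$
By $(\ast)$, $\pi(a,p)+\pi(p,a)\ge1$. So if $a$ and $p$ are drawn independently from the same distribution on $\mathcal P$, then $\mathbb E\,\pi(a,p)\ge\frac12$. Thus, in the zero-sum game with payoff $\pi$, the maximizer can secure $\frac12$ against any mixed strategy by copying it. By the minimax theorem, there is a distribution $\nu$ on $\mathcal P$ with
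$$\mathbb E_{a\sim\nu}\,\pi(a,p)\ge\tfrac12\qquad\text{for all }p\in\mathcal P.$$

Draw $a\sim\nu$ independently of $S$, and set $X_e=(a_e+\varepsilon)\mathbf 1[e\in S]$. Since $S$ is $N$-thin, $\mathbb E|X|\le(b+\varepsilon m)/N\le1$.

Given $p$ with $|p|\le b$, round each coordinate down to a multiple of $\varepsilon$ to obtain $p^-\in\mathcal P$. If $e\in S$ and $a_e\ge p_e^-$, then $X_e>p_e$. Hence $\Pr[X\succ_ip]\ge\mathbb E_{a\sim\nu}\,\pi(a,p^-)\ge\frac12$. ∎

**Proposition 6.** If each of $q\ge1$ agents has supply $34q$, then all of them can be given pairwise disjoint acceptable sets.

*Proof.* Lemma 5, with $N=34q$ and $b=34q-3$, provides distributions that satisfy the hypotheses of Lemma 4. Take $x_1,\dots,x_q$ from Lemma 4 and let
$$A_i=\Big\{e:x_{i,e}>\sum_{j\ne i}x_{j,e}\Big\}.$$
Each $A_i$ is acceptable for $i$. A good $e\in A_i\cap A_j$ with $i\ne j$ would satisfy $x_{i,e}>x_{j,e}>x_{i,e}$, so the sets are disjoint. ∎

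*Proof of Theorem 2.* Apply Proposition 6 with $q=n$ and $\theta_i=\mathrm{APS}_i(34n)$.

For optimality we use the standard example of rows and columns. Fix any $N$ and let $M=[N]\times[N]$. For nonempty $T$, let $v_1(T)=1$ if $T$ contains a full row, and $v_1(T)=\frac12$ otherwise. Define $v_2$ in the same way with columns. Any further agents have arbitrary valuations.

Both $v_1$ and $v_2$ are monotone and subadditive, and $\mathrm{MMS}_1(N)=\mathrm{MMS}_2(N)=1$. Every row meets every column, so in any allocation one of these two agents gets value at most $\frac12$. ∎

## 4. Proof of Theorem 3

The next lemma is the partial allocation lemma of Seddighin and Seddighin [SS25], which extends Feige's rounding method [Fei09]. They state it for partitions. We need it for thin random sets, so we include a proof. The idea of bidding the maximum of samples of the opponents' bids also underlies the proof in [MNP+26, Appendix B].

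**Lemma 7.** Let $k,q\ge1$ be integers. If each of $q$ agents has supply $kq$, then all but at most $q/(k+1)$ of them can be given pairwise disjoint acceptable sets.

*Proof.* Choose $\varepsilon>0$ such that $1/\varepsilon$ is an integer and $\varepsilon m<1/(k+1)$. Consider the finite game in which agent $i$ chooses $x_i\in\{0,\varepsilon,2\varepsilon,\dots,2\}^M$. She *wins* if $x_i\succ_i\max_{j\ne i}x_j$, where an empty maximum is $0$. Her payoff is $\mathbf 1[i\text{ wins}]-|x_i|$. In any outcome, the goods on which each winner bids strictly highest form disjoint acceptable sets.

Let $X_1,\dots,X_q$ be the independent random bids of a mixed Nash equilibrium, and put $c=\sum_j\mathbb E|X_j|$. A bid $x$ with $|x|>1$ has negative payoff, while the zero bid has nonnegative payoff. So $|X_j|\le1$ always.

Fix an agent $i$, and let $S$ witness her supply. Let $P^0=\max_{j\ne i}X_j$, and let $P^1,\dots,P^k$ be copies of $P^0$. Take $S,P^1,\dots,P^k$ independent of each other and of the equilibrium bids. Consider the deviation
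$$Z_e=\Big(\varepsilon+\max_{1\le r\le k}P^r_e\Big)\mathbf 1[e\in S].$$
This is a legal mixed strategy, since its coordinates are multiples of $\varepsilon$ and are at most $1+\varepsilon\le2$. Since $S$ is $kq$-thin and $\mathbb E|P^r|\le c$,
$$\mathbb E|Z|\le\frac{\varepsilon m+kc}{kq}\le\frac{\varepsilon m+c}{q}.$$

For $0\le r\le k$, let
$$W_r=\Big\{e\in S:P^r_e\le\max_{s\in\{0,\dots,k\}\setminus\{r\}}P^s_e\Big\}.$$
At each good, at most one of $P^0,\dots,P^k$ is the strict maximum. So $W_r\cup W_s=S$ whenever $r\ne s$. By $(\ast)$, at most one of $W_0,\dots,W_k$ is unacceptable. By symmetry, $W_0$ is acceptable with probability at least $k/(k+1)$. Since $Z_e>P^0_e$ for all $e\in W_0$, the deviation wins with at least this probability.

The equilibrium condition now gives
$$\Pr[i\text{ wins}]-\mathbb E|X_i|\ \ge\ \frac k{k+1}-\frac{\varepsilon m+c}q .$$
Summing over $i$ cancels $c$. So the expected number of winners is at least
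$$\frac{kq}{k+1}-\varepsilon m>\frac{kq-1}{k+1}.$$
Some outcome therefore has $h$ winners with $(k+1)h>kq-1$. By integrality, $h\ge kq/(k+1)$. ∎

*Proof of Theorem 3.* Put $\theta_i=\mathrm{APS}_i(n)$, so that every agent has supply $n$. We serve the agents in four rounds, stopping early if none remain. Every round uses the whole set $M$, so unserved agents keep supply $n$.

1. Apply Lemma 7 with $k=1$. At most $n/2$ agents remain.
2. Apply Lemma 7 to these agents with $k=2$. At most $n/6$ agents remain.
3. Apply Lemma 7 to these agents with $k=6$. At most $n/42$ agents remain.
4. The number $q$ of remaining agents satisfies $34q\le n$. Proposition 6 serves all of them.

Every agent receives an acceptable set, and every good is used at most once per round. ∎

## 5. Proof of Theorem 1

Theorem 3 and Theorem F already give an allocation with
$$v_i(A_i)\ge\tfrac18\mathrm{APS}_i(n)-\tfrac34\max_{e}v_i(\{e\}).$$
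To control the second term, we first allocate small sets greedily, as has been done for XOS valuations [AMSS23, FG25]. We then round with respect to auxiliary valuations in which single goods count for little.

Agents with $\mathrm{APS}_i(n)=0$ can be deleted, since this does not decrease the other agents' shares. Scale the remaining valuations so that $\mathrm{APS}_i(n)=11$, and let $S_i$ be an $n$-thin random set that always satisfies $v_i(S_i)\ge11$. Call a set $T$ *poor* for $i$ if $v_i(T)<1$. We must give every agent a set that is not poor for her.

**Step 1: allocate small sets.** Consider the pairs $(i,T)$ in which $i$ is a remaining agent, $T$ is a set of at most six remaining goods, and $v_i(T)\ge1$. While such a pair exists, choose one with $|T|$ minimum, give $T$ to $i$, and remove both. Each good $e\in T$ receives the *rank* $r(e)=|T|$.

Let $g$ be the number of agents served in this step. If $g=n$ we are done, so assume $n'=n-g\ge1$. Let $R$ be the set of removed goods, and let $M'=M\setminus R$. For $L\subseteq R$, define
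$$\omega(L)=\sum_{e\in L}\frac1{r(e)}.$$
Each allocated set has weight $1$, so $\omega(R)=g$. Every remaining agent $i$ has the following two properties.

* **(P1)** Every set of at most six goods of $M'$ is poor for $i$.
* **(P2)** If $T\subseteq R$ and $|T|<r(e)$ for all $e\in T$, then $T$ is poor for $i$.

Property (P1) is the stopping condition. For (P2), we may assume $T\ne\emptyset$. Consider the first iteration that removed a good of $T$. At its start, agent $i$ and all of $T$ were available, and the chosen set was larger than $T$. By the minimality of that choice, $T$ is poor for $i$.

**Step 2: bound the loss.** We claim that for every remaining agent $i$,
$$L\subseteq R,\ \ \omega(L)<1\quad\Longrightarrow\quad v_i(L)<2. \tag{5}$$
All ranks are at most $6$, so $|L|\le5$. Also, $L$ contains no good of rank $1$. In each of the following cases we split $L$ into at most two sets that are poor by (P2).

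* If $|L|\le2$, split $L$ into singletons.
* If $|L|=3$, at most one good has rank $2$, since $\frac12+\frac12=1$. Split $L$ into a good of least rank and the remaining pair.
* If $|L|=4$, all ranks are at least $3$, since $\frac12+\frac36=1$. Split $L$ into two pairs.
* If $|L|=5$, all ranks are at least $4$, since $\frac13+\frac46=1$. Split $L$ into a pair and a triple.

Subadditivity now gives (5).

Since $S_i$ is $n$-thin, $\mathbb E\,\omega(S_i\cap R)\le g/n$. By Markov's inequality, the event $\omega(S_i\cap R)<1$ has probability at least $1-g/n=n'/n$. Let $S_i'$ have the distribution of $S_i\setminus R$ conditioned on this event. For every good $e$,
$$\Pr[e\in S_i']\le\frac{1/n}{n'/n}=\frac1{n'}.$$
So $S'_i$ is an $n'$-thin random subset of $M'$. By (5) and subadditivity, it always satisfies
$$v_i(S_i')>11-2=9. \tag{6}$$

**Step 3: auxiliary valuations.** For a remaining agent $i$ and $T\subseteq M'$, define
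$$w_i(T)=\min\Big\{k+\frac{|J|}6\ :\ T\subseteq J\cup T_1\cup\dots\cup T_k\Big\}.$$
The minimum is over integers $k\ge0$, sets $J\subseteq M'$, and sets $T_1,\dots,T_k\subseteq M'$ that are poor for $i$.

Clearly $w_i(\emptyset)=0$ and $w_i$ is monotone. It is subadditive because covers of two sets combine into a cover of their union. Moreover:

* **(W1)** $w_i(\{e\})\le\frac16$ for every $e\in M'$.
* **(W2)** $w_i(T)\le1$ if $T$ is poor for $i$.
* **(W3)** $v_i(T)\le\lceil w_i(T)\rceil$ for every $T\subseteq M'$.

The first two properties are immediate. For (W3), take an optimal cover of $T$. By (P1), its set $J$ is a union of $\lceil|J|/6\rceil$ poor sets. So $T$ is covered by $k+\lceil|J|/6\rceil=\lceil w_i(T)\rceil$ poor sets, and (W3) follows from subadditivity.

By (6) and (W3), $w_i(S_i')>9$ always. Thus, in the instance with goods $M'$, the $n'$ remaining agents and the valuations $w_i$, every agent's anyprice share is strictly greater than $9$.

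**Step 4: round.** Theorem 3, applied to this instance, gives a $4$-multi-allocation $(B_i)$ of $M'$ with $w_i(B_i)>9/2$. By (W1), Theorem F applies with $d=4$ and $\delta_i=\frac16$. It gives an allocation $(A_i)$ of $M'$ with
$$w_i(A_i)\ \ge\ \frac{w_i(B_i)}4-\frac34\cdot\frac16\ >\ \frac98-\frac18\ =\ 1.$$
By (W2), $A_i$ is not poor for $i$. Together with the sets from Step 1, this is an allocation in which every agent has value at least $1=\mathrm{APS}_i(n)/11$. ∎

## 6. Concluding remarks

Feige [Fei26] shows that a universal $\rho$-MMS guarantee for subadditive valuations yields a lottery over $\rho$-MMS allocations with an additional ex-ante guarantee. Each agent receives in expectation at least a $\min\{\rho/(2+\rho),1/4\}$ fraction of her *maximum expectation share*, which is the largest average part value of an $n$-partition. Theorem 1 therefore gives $1/11$ of the MMS ex post and $1/23$ of that share ex ante, simultaneously.

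The optimal MMS guarantee for subadditive valuations lies between $1/11$ and $1/2$. We leave open its exact value, efficient computation, and the extension of Theorem 1 to unequal entitlements.
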